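\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[The singular set of scalar minimizers]{A codimension two bound for the singular set of scalar minimizers of convex functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the singular set of a scalar minimizer of $\int F(\nabla u)\,dx$ in $\R^n$ has Hausdorff dimension at most $n-2$, in two situations where the Hessian of $F$ is not controlled from above. For an arbitrary strictly convex $F$, all blow-ups of a Lipschitz minimizer are linear outside a set of this dimension. For a smooth elliptic $F$ with $(p,q)$-growth, bounded minimizers are smooth outside a closed set of this dimension, with no restriction on the gap between $p$ and $q$.
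\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $\Omega$ be an open subset of $\R^n$, $n\ge2$, and let $F:\R^n\to\R$ be a convex function. We consider real valued minimizers of the functional
\begin{equation}\label{eq-J}
\int_\Omega F(\nabla u)\,dx .
\end{equation}
When $F$ is differentiable, the Euler--Lagrange equation is $\dv \nabla F(\nabla u)=0$. If $F$ is smooth and the eigenvalues of $D^2F$ lie between two positive constants, then minimizers are smooth by the theorem of De Giorgi and Nash, which solved Hilbert's 19th problem. Without these two bounds minimizers may have singularities, and one would like to know how many.

\begin{defn}[Minimizers, flat points and continuity points]\label{defn-main}
A function $u\in W^{1,1}_{loc}(\Omega)$ with $F(\nabla u)\in L^1_{loc}(\Omega)$ is called a \emph{minimizer} if
$$\int_U F(\nabla u)\,dx\le\int_U F(\nabla u+\nabla\varphi)\,dx$$
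for all open $U\Subset\Omega$ and all $\varphi\in W^{1,1}(\Omega)$ with compact support in $U$. We call $x\in\Omega$ a \emph{flat point} of $u$ if
$$\beta(x,r):=\frac1r\,\inf_{\ell\ \mathrm{affine}}\|u-\ell\|_{L^\infty(B_r(x))}\to0,\qquad\mbox{as } r\to0 .$$
We call $x$ a \emph{continuity point of $\nabla u$} if $\|\nabla u-z\|_{L^\infty(B_r(x))}\to0$, as $r\to0$, for some $z\in\R^n$.
\end{defn}

If $u$ is Lipschitz, then $x$ is flat exactly when all blow-ups of $u$ at $x$, that is, all limits of $(u(x+r\,\cdot)-u(x))/r$ along sequences $r\to0$, are linear. There are two well studied ways in which uniform ellipticity fails.

\smallskip
\emph{Strictly convex integrands.} Here $u$ is Lipschitz, but $D^2F$ may degenerate and blow up on arbitrary sets of slopes. Such integrands occur as surface tensions of random interfaces. D. De Silva and O. Savin \cite{DS} proved $C^1$ regularity in the plane under assumptions on the sets where ellipticity fails; see also \cite{CF,LL} and the survey \cite{Mo2}. C. Mooney \cite{Mo1} found a strictly convex $F$ on $\R^4$ with a nonlinear minimizer that is homogeneous of degree one. Hence the set of non-flat points can have dimension $n-4$. The best upper bound known to us is due to X. Lamy and R. Tione \cite{LT}. For Lipschitz solutions of $\dv G(\nabla u)=0$, where $G$ is continuous and strictly monotone, they show that $\nabla u$ has vanishing mean oscillation outside an $\mathcal H^{n-1}$-null set.

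\smallskip
\emph{Integrands with $(p,q)$-growth.} Here $F$ is smooth and
\begin{equation}\label{eq-pq}
\lambda\,(1+|z|)^{p-2}\,I\le D^2F(z)\le\Lambda\,(1+|z|)^{q-2}\,I,\qquad 1<p\le q<\infty ,
\end{equation}
so ellipticity is lost at large slopes. The theory was initiated by P. Marcellini \cite{Ma1,Ma2}. Minimizers are locally Lipschitz if $q/p<1+2/(n-1)$, see \cite{BS,BS2}, and they can be unbounded if $q/p$ is large, see \cite{Gia,Ma2}. \emph{Bounded} minimizers, which include all solutions of the Dirichlet problem with bounded data, are locally Lipschitz if $q<p+2$; see \cite{Ch,BF} and, for higher differentiability when $q\le p+2$, \cite{CKP}. Partial regularity for convex integrands of standard growth goes back to \cite{AG}. We know of no earlier bound on the dimension of the singular set that is valid for all $p$ and $q$.

\medskip
If $D^2F$ is bounded from above and from below, difference quotients give $u\in W^{2,2}_{loc}$, and the natural exceptional sets for such functions have dimension $n-2$. It is natural to ask whether this dimension bound survives in the two situations above, where that argument is not available. We will show that it does.

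In the second situation we need much less than \eqref{eq-pq}. We assume that for some $q\ge2$ and $\Lambda>0$
\begin{equation}\label{eq-G}
F(z)\le\Lambda\,(1+|z|)^q,\qquad z\in\R^n,
\end{equation}
and that for some $m\ge2$ and $\lambda>0$
\begin{equation}\label{eq-M}
(\zeta-\zeta')\cdot(z-z')\ge\lambda\,\frac{|z-z'|^m}{(1+|z|+|z'|)^{m-1}},\qquad\mbox{for all }\zeta\in\partial F(z),\ \zeta'\in\partial F(z').
\end{equation}
No relation between $q$, $m$ and $n$ is imposed. Condition \eqref{eq-M} holds with $m=2$ if $D^2F(z)\ge \lambda(1+|z|)^{-1}I$. In particular, \eqref{eq-pq} implies \eqref{eq-G} and \eqref{eq-M}, after adjusting the constants. Both conditions also hold for $|z|^p$ and for $\sum_i|z_i|^{p_i}$, where $p,p_i>1$, and they are preserved if we add any convex function of polynomial growth, differentiable or not. Our main result is the following.

\begin{thm}\label{thm}
Let $u$ be a minimizer of \eqref{eq-J} in $\Omega\subset\R^n$.
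\begin{enumerate}
\item[(a)] Assume that $F$ is strictly convex and that $u$ is locally Lipschitz. Then the set of non-flat points of $u$ has Hausdorff dimension at most $n-2$. At every flat point $\nabla u$ has vanishing mean oscillation.
\item[(b)] Assume that $F$ satisfies \eqref{eq-G} and \eqref{eq-M} and that $u$ is locally bounded. Then all points outside a set of Hausdorff dimension at most $n-2$ are continuity points of $\nabla u$. There is a relatively closed set $\Sigma\subset\Omega$ with $\dim_{\mathcal H}\Sigma\le n-2$ such that $u$ is locally Lipschitz in $\Omega\setminus\Sigma$. If in addition $F$ is smooth and $D^2F>0$, then $u\in C^\infty(\Omega\setminus\Sigma)$.
\end{enumerate}
\end{thm}

For gradient fields, part (a) lowers the bound of \cite{LT} by a full dimension. It does not apply to the non-variational equations that are also treated there. Part (b) applies to \eqref{eq-pq} for all $1<p\le q<\infty$. We do not claim that the value $n-2$ is attained, and in part (a) we do not claim that the blow-up at a flat point is unique.

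\medskip
Let us describe the \emph{idea} of the proof, supposing that $F$ and $u$ are smooth. Let $F^*$ be the Legendre transform of $F$ and let $\sigma=\nabla F(\nabla u)$ be the stress. We form the lower envelope of a family of translates of $u$,
\begin{equation}\label{eq-env}
y\mapsto\min_x\Big[\,u(x)+t\,F^*\Big(\frac{y-x}{t}\Big)\Big].
\end{equation}
If the minimum is attained at $x$, then $y=x+t\sigma(x)$. The equation $\dv\sigma=0$ is now used twice. Pointwise, it shows that the map $x\mapsto x+t\sigma(x)$ has Jacobian at most $1$ at such contact points. In integral form, it shows that the same map preserves weighted volume up to an error $O(t^2)$, rather than $O(t)$. Therefore the points that are not contact points have measure $O(t^2)$, and this exponent $2$ becomes the codimension in Theorem \ref{thm}. The constant involves $\int|\sigma|^2$. But at contact points $t F^*(\sigma)$ is bounded in terms of the oscillation of $u$. So the estimate improves the integrability of $\sigma$, and after finitely many steps we obtain $\sigma\in L^2$, whatever the value of $q$.

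\smallskip
The paper is \emph{organized} as follows. In section \ref{sec-contact} we prove Theorem \ref{thm1}, which is the measure estimate just described. In section \ref{sec-sing} we derive the dimension bounds, Theorem \ref{thm2} for Lipschitz minimizers and Theorem \ref{thm3} for bounded ones. Together they give Theorem \ref{thm}.

\begin{remark}[Related methods]
Sliding a family of test functions and applying the area formula to the contact map is the Alexandrov--Bakelman--Pucci method, in the form given to it by X. Cabr\'e \cite{Ca} and O. Savin \cite{Sa}. Test functions adapted to a degenerate operator appear for instance in \cite{BK}, and the arithmetic-geometric mean inequality is applied to the Jacobian as in \cite{CRS}. The formal limit $t\to0$ of our argument is the identity $\int\eta\,\tr (D\sigma\, D\sigma)=\int D^2\eta(\sigma,\sigma)$. Identities of this kind underlie the Sobolev estimates for the stress in \cite{CM,GM}, where structure or ellipticity conditions are used to compare $\tr(D\sigma\, D\sigma)$ with $|D\sigma|^2$. Working at a fixed $t>0$ allows us to do without such a comparison. Proposition \ref{prop-eps} is a statement of the type ``flatness localizes the gradient''. Such statements are known near elliptic slopes \cite{Sa,CF} and for Lipschitz solutions in the plane \cite{LT}. We prove the version that we need by a De Giorgi iteration.
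\end{remark}

\begin{remark}[On the assumptions]
Strict convexity is necessary in (a). Suppose that $F$ is affine on a segment $[a,b]$ with $a\ne b$. Then $F$ has a common subgradient at all points of the segment, so every function whose gradient lies in $[a,b]$ is a minimizer. If $K\subset\R$ is a self-similar Cantor set of dimension $d<1$, the minimizer
$$u(x)=\tfrac12\,(a+b)\cdot x+\tfrac12\dist\big((b-a)\cdot x,\,K\big)$$
has no flat point in $\{(b-a)\cdot x\in K\}$, a set of dimension $n-1+d$. Concerning \eqref{eq-M}, we note that for integrands of linear growth whose ellipticity decays fast enough, bounded minimizers in $BV$ may jump across a hypersurface \cite{Gm}; see also \cite{DF}.
\end{remark}

\section{The measure of the contact set}\label{sec-contact}

We write $B_r$ for the open ball of radius $r$ about the origin, and $|E|$ for the outer Lebesgue measure of $E$. We say that $F$ is \emph{superlinear} if $F(z)/|z|\to\infty$ as $|z|\to\infty$. If $F$ is strictly convex and superlinear, then
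$$F^*(\zeta):=\sup_{z}\,\big(\zeta\cdot z-F(z)\big)$$
is finite and of class $C^1$, and $z=\nabla F^*(\zeta)$ if and only if $\zeta\in\partial F(z)$.

Let $u$ be a minimizer in a neighborhood of $\ov B_3$. For $t>0$ we define the \emph{contact set} $G_t$ as the set of all $x\in B_1$ for which there exist $a\in\R$ and $\zeta\in\R^n$ with
\begin{equation}\label{eq-contact}
-t\Big[F^*\Big(\zeta-\frac ht\Big)-F^*(\zeta)\Big]\le u(x+h)-a\le t\Big[F^*\Big(\zeta+\frac ht\Big)-F^*(\zeta)\Big]
\end{equation}
for a.e. $h\in B_1$. For $F(z)=|z|^2/2$ this says that $u$ is touched at $x$ from both sides by paraboloids of opening $1/t$. The goal of this section is the next estimate.

\begin{thm}\label{thm1}
Let $F$ be strictly convex and superlinear, and assume that $|z|-\Lambda\le F(z)\le\Lambda(1+|z|)^q$ for some $q\ge2$. Let $u$ be a minimizer in a neighborhood of $\ov B_3$, such that $|u|\le M$ there and $\int_{B_3}F(\nabla u)\,dx\le M$. Then
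$$|B_1\setminus G_t|\le C\,t^2,\qquad\mbox{for all } 0<t\le t_0,$$
where $C$ and $t_0>0$ depend only on $n$, $q$, $\Lambda$ and $M$.
\end{thm}

The lower bound on $F$ only fixes a constant, since $F$ is superlinear. Note that $C$ does not depend on the modulus of convexity of $F$.

We first reduce to smooth solutions. Fix an even mollifier $\phi\ge0$ supported in $B_1$. We will use the following classical facts, see \cite{Giu}. Suppose that $H$ is smooth with $D^2H>0$ and that $g$ is smooth near $\ov B_3$. Then $g|_{\partial B_3}$ satisfies the bounded slope condition, and $\int_{B_3}H(\nabla v)$ has a minimizer among Lipschitz functions with boundary values $g$. This minimizer obeys the maximum principle, it is smooth in $B_3$, and it solves $\dv\nabla H(\nabla v)=0$.

\begin{lem}[Approximation]\label{lem-approx}
Let $F$ be strictly convex and superlinear, and let $u$ be a minimizer with $|u|\le M$ in a neighborhood of $\ov B_3$. There exist $\delta_k\in(0,1]$ with $\delta_k\to0$, and $u_k\in C^\infty(B_3)\cap C(\ov B_3)$, such that for
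\begin{equation}\label{eq-Fk}
F_k(z):=\int F(z-\delta_k y)\,\phi(y)\,dy+\delta_k|z|^2
\end{equation}
we have $\dv\nabla F_k(\nabla u_k)=0$ and $|u_k|\le M$ in $B_3$. Moreover, $u_k\to u$ a.e. in $B_3$ and
\begin{equation}\label{eq-energy}
\limsup_{k\to\infty}\int_{B_3}F(\nabla u_k)\,dx\le\int_{B_3}F(\nabla u)\,dx .
\end{equation}
\end{lem}

\begin{proof}
Let $g_k$ be mollifications of $u$. Then $|g_k|\le M$ on $\ov B_3$ and $g_k\to u$ in $W^{1,1}(B_3)$. By Jensen's inequality, $\limsup\int_{B_3}F(\nabla g_k)\le\int_{B_3}F(\nabla u)$. Since $\nabla g_k$ is bounded for each $k$, we can choose $\delta_k\le1/k$ so small that
$$\int_{B_3}F_k(\nabla g_k)\,dx\le\int_{B_3}F(\nabla g_k)\,dx+\frac1k .$$
Let $u_k$ be the Lipschitz minimizer of $\int_{B_3}F_k(\nabla v)$ with boundary values $g_k$. It is smooth, solves the equation, and satisfies $|u_k|\le M$. Jensen's inequality gives $F\le F_k$, and \eqref{eq-energy} follows.

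Because $F$ is superlinear, a subsequence of $u_k$ converges weakly in $W^{1,1}(B_3)$ and a.e. to some $v\in u+W^{1,1}_0(B_3)$. By lower semicontinuity $\int_{B_3}F(\nabla v)\le\int_{B_3}F(\nabla u)$. If $v\ne u$, strict convexity would show that $(u+v)/2$, extended by $u$ outside $B_3$, has less energy than $u$. Hence $v=u$.
\end{proof}

In Lemmas \ref{lem-jac} and \ref{lem-measure} and in Proposition \ref{prop-boot} we work in the following setting. The function $H$ is smooth, $D^2H$ is bounded below by some positive multiple of $I$, and
\begin{equation}\label{eq-H}
|z|-\Lambda\le H(z)\le\Lambda(1+|z|)^q .
\end{equation}
The function $v\in C^\infty(B_3)\cap C(\ov B_3)$ and its stress $\sigma:=\nabla H(\nabla v)$ satisfy
\begin{equation}\label{eq-v}
\dv\sigma=0\ \mbox{ in } B_3,\qquad |v|\le M,\qquad\int_{B_3}|\nabla v|\,dx\le M .
\end{equation}
Unless stated otherwise, constants depend only on $n,q,\Lambda,M$. With $q'=q/(q-1)$, the bounds \eqref{eq-H} and convexity imply
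\begin{equation}\label{eq-Hstar}
H^*(0)\le\Lambda,\qquad H^*(\zeta)\ge c\,|\zeta|^{q'}-C,\qquad|\nabla H(z)|\le C(1+|z|)^{q-1}.
\end{equation}
For $y\in\ov B_2$ and $0<t\le1$, we call $x\in\ov B_3$ a \emph{contact point with vertex $y$} if the function
\begin{equation}\label{eq-slide}
w\mapsto v(w)+t\,H^*\Big(\frac{y-w}{t}\Big),\qquad w\in\ov B_3,
\end{equation}
attains its minimum at $x$. Every $y\in\ov B_2$ has at least one contact point. We denote by $A_t$ the compact set of all contact points with vertices in $\ov B_2$, and we set
$$\Phi_t(x):=x+t\,\sigma(x).$$

\begin{lem}[The contact map]\label{lem-jac}
There exist $C_0$ and $t_0>0$ with the following property. If $0<t\le t_0$ and $x$ is a contact point with vertex $y\in\ov B_2$, then
$$|x-y|\le C_0\,t^{1/q}\le\frac12,\qquad y=\Phi_t(x),\qquad|\sigma(x)|^{q'}\le\frac{C_0}{t},$$
and $0\le\det D\Phi_t(x)\le1$.
\end{lem}

\begin{proof}
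Comparing the values of \eqref{eq-slide} at $x$ and at $y$ gives $tH^*((y-x)/t)\le2M+tH^*(0)$. By \eqref{eq-Hstar} we obtain $|(y-x)/t|^{q'}\le C/t$, that is $|x-y|\le Ct^{1/q}$. For small $t$ the minimum is therefore interior, and $\nabla v(x)=\nabla H^*((y-x)/t)$. This means that $(y-x)/t=\sigma(x)$, which proves the first three claims.

Set $S:=D^2H(\nabla v(x))$, so that $D^2H^*(\sigma(x))=S^{-1}$. The second order condition at the minimum is $D^2v(x)+t^{-1}S^{-1}\ge0$. The matrix $D\Phi_t(x)=I+t\,S\,D^2v(x)$ is similar to
$$I+t\,S^{1/2}D^2v(x)\,S^{1/2}=t\,S^{1/2}\big(D^2v(x)+t^{-1}S^{-1}\big)S^{1/2}\ge0 .$$
So its eigenvalues are real and nonnegative. Their sum is $n+t\dv\sigma(x)=n$. By the arithmetic-geometric mean inequality their product is at most $1$.
\end{proof}

The next lemma is the key estimate.

\begin{lem}[The volume balance]\label{lem-measure}
Let $1\le\rho<\rho'\le2$ and $0<s\le2$. There exist $C$ and $t_1>0$, which depend also on $\rho'-\rho$, such that
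$$|B_\rho\setminus A_t|\le C\,t^s\int_{B_{\rho'}}|\sigma|^s\,dx,\qquad\mbox{for all }0<t\le t_1 .$$
\end{lem}

\begin{proof}
Set $\delta:=(\rho'-\rho)/4$ and choose $t_1\le t_0$ with $C_0t_1^{1/q}\le\delta$. Fix $\eta\in C_c^\infty(B_{\rho+2\delta})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{\rho+\delta}$. By Lemma \ref{lem-jac}, the support of $\eta$ is contained in $\Phi_t(A_t\cap B_{\rho'})$. The area formula and the bound on the Jacobian yield
$$\int_{B_{\rho'}}\eta\,dy\le\int_{A_t\cap B_{\rho'}}\eta(\Phi_t)\,|\det D\Phi_t|\,dx\le\int_{A_t\cap B_{\rho'}}\eta(\Phi_t)\,dx .$$
Subtracting both sides from $\int_{B_{\rho'}}\eta(\Phi_t)\,dx$ we find
\begin{equation}\label{eq-balance}
\int_{B_{\rho'}\setminus A_t}\eta(\Phi_t)\,dx\le\int_{B_{\rho'}}\big[\eta(x+t\sigma)-\eta(x)\big]\,dx .
\end{equation}
If $s\le1$, the integrand on the right is at most $C|t\sigma|^s$. If $1<s\le2$, we use that $\int\sigma\cdot\nabla\eta\,dx=0$ to replace it by
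$$\eta(x+t\sigma)-\eta(x)-t\sigma\cdot\nabla\eta(x)\le C\min\big(|t\sigma|,|t\sigma|^2\big)\le C\,|t\sigma|^s .$$
In both cases the right hand side of \eqref{eq-balance} is at most $Ct^s\int_{B_{\rho'}}|\sigma|^s$.

If $x\in B_\rho$ and $t|\sigma(x)|\le\delta$, then $\eta(\Phi_t(x))=1$. Hence
$$|B_\rho\setminus A_t|\le\int_{B_{\rho'}\setminus A_t}\eta(\Phi_t)\,dx+\big|B_\rho\cap\{t|\sigma|>\delta\}\big| ,$$
and Chebyshev's inequality bounds the last term in the required way.
\end{proof}

We now play Lemma \ref{lem-measure} against the bound for $\sigma$ on $A_t$. Only here and in Lemma \ref{lem-jac} does the growth of $H$ enter.

\begin{prop}[Square integrability of the stress]\label{prop-boot}
We have $\int_{B_{3/2}}|\sigma|^2\,dx\le C$. Consequently, after decreasing $t_0$,
$$|B_1\setminus A_t|\le C\,t^2,\qquad\mbox{for all }0<t\le t_0 .$$
\end{prop}

\begin{proof}
Define
$$s_0:=\frac1{q-1}\le1,\qquad s_{j+1}:=\min\Big(2,\ \frac{1+q'}2\,s_j\Big).$$
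Since $q'>1$, there is a first index $N=N(q)\ge1$ with $s_N=2$. Let $\rho_j:=2-j/(2N)$. We claim that
\begin{equation}\label{eq-induct}
\int_{B_{\rho_j}}|\sigma|^{s_j}\,dx\le C,\qquad j=0,\dots,N .
\end{equation}
For $j=0$ this follows from \eqref{eq-Hstar} and \eqref{eq-v}. Assume that it holds for some $j<N$. Lemma \ref{lem-measure} gives $|B_{\rho_{j+1}}\setminus A_t|\le Ct^{s_j}$ for $t\le t_1$. Given a large number $\tau$, we take $t=C_0\,\tau^{-q'}$. Then $|\sigma|\le\tau$ on $A_t$ by Lemma \ref{lem-jac}, and therefore
$$\big|B_{\rho_{j+1}}\cap\{|\sigma|>\tau\}\big|\le C\,\tau^{-q's_j}.$$
As $s_{j+1}<q's_j$, this implies \eqref{eq-induct} for $j+1$. The case $j=N$ is the first assertion. The second one is Lemma \ref{lem-measure} with $\rho=1$, $\rho'=3/2$ and $s=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $F_k$ and $u_k$ be as in Lemma \ref{lem-approx}, and let $\sigma_k:=\nabla F_k(\nabla u_k)$. For large $k$ the pair $(F_k,u_k)$ satisfies \eqref{eq-H} and \eqref{eq-v}, with larger values of $\Lambda$ and $M$ that do not depend on $k$. Here we use $q\ge2$ and \eqref{eq-energy}. The same is true for $(F_k,\tilde u_k)$, where $\tilde u_k(x):=-u_k(-x)$, because the stress of $\tilde u_k$ is $\sigma_k(-x)$.

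Fix $t\le t_0$. Let $E_k$ be the set of all $x\in B_1$ such that $x$ is a contact point for $u_k$ and $-x$ is a contact point for $\tilde u_k$. By Proposition \ref{prop-boot} we have $|B_1\setminus E_k|\le Ct^2$. Let $x\in E_k$ and $\zeta_k:=\sigma_k(x)$. The two vertices are $x+t\zeta_k$ and $-x+t\zeta_k$. Evaluating \eqref{eq-slide} at $w=x+h$ for $u_k$, and at $w=-x-h$ for $\tilde u_k$, we get
\begin{equation}\label{eq-contactk}
\begin{split}
u_k(x+h)-u_k(x)&\ge-t\big[F_k^*(\zeta_k-h/t)-F_k^*(\zeta_k)\big],\\
u_k(x+h)-u_k(x)&\le t\big[F_k^*(\zeta_k+h/t)-F_k^*(\zeta_k)\big],
\end{split}
\end{equation}
for all $h\in B_1$. In addition, $|\zeta_k|^{q'}\le C_0/t$ and $|u_k(x)|\le M$.

Since $F\le F_k$ and $F_k\to F$ pointwise, we have $F_k^*\to F^*$ pointwise, and then locally uniformly by convexity. Let $E$ be the set of points that belong to infinitely many $E_k$. By Fatou's lemma $|B_1\setminus E|\le Ct^2$. For $x\in E$ we choose a subsequence along which $x\in E_k$, $u_k(x)\to a$ and $\zeta_k\to\zeta$. Passing to the limit in \eqref{eq-contactk} gives \eqref{eq-contact} for a.e. $h\in B_1$. Thus $E\subset G_t$, and the theorem follows.
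\end{proof}

\section{The size of the singular set}\label{sec-sing}

In this section we turn the measure estimate into dimension estimates. If $u$ is a minimizer, then so is $u(x_0+r\,\cdot)/r$, for the same $F$. Since Hausdorff dimension is stable under countable unions, it is enough to consider minimizers in $B_4$ and to study the points of $B_{1/2}$. We will prove the following two results.

\begin{thm}\label{thm2}
Let $F$ be strictly convex and let $u$ be a Lipschitz minimizer in $B_4$. Then the set of non-flat points in $B_{1/2}$ has Hausdorff dimension at most $n-2$. At each flat point $x$ we have
$$\lim_{r\to0}\ \inf_{z\in\R^n}\ r^{-n}\int_{B_r(x)}|\nabla u-z|\,dy=0 .$$
\end{thm}

\begin{thm}\label{thm3}
Let $F$ satisfy \eqref{eq-G} and \eqref{eq-M}, and let $u$ be a bounded minimizer in $B_4$. Then the set of points of $B_{1/2}$ that are not continuity points of $\nabla u$ has Hausdorff dimension at most $n-2$.
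\end{thm}

Both rest on the same covering argument. Throughout, $r_j:=2^{-j}$.

\begin{lem}[The exceptional set]\label{lem-Z}
Under the assumptions of Theorem \ref{thm1}, there is a set $Z\subset B_{1/2}$ with $\dim_{\mathcal H}Z\le n-2$ that has the following property. For each $x\in B_{1/2}\setminus Z$ there exists $\alpha\in(0,1)$ such that, for all large $j$, we can find $\zeta_j\in\R^n$ and an affine function $\ell_j$ with gradient $z_j=\nabla F^*(\zeta_j)$ and
\begin{equation}\label{eq-flat}
\|u-\ell_j\|_{L^\infty(B_{r_j}(x))}\le2r_j\sup_{|e|\le2r_j^\alpha}\big|\nabla F^*(\zeta_j+e)-\nabla F^*(\zeta_j)\big| .
\end{equation}
\end{lem}

\begin{proof}
Fix $\alpha\in(0,1)$ and set $t_j:=r_j^{1-\alpha}$. For large $j$, let $N_j$ be the set of all $x\in B_{1/2}$ such that $B_{r_j}(x)\cap G_{t_j}=\emptyset$. Take a maximal family of disjoint balls of radius $r_j$ with centers in $N_j$. These balls lie in $B_1\setminus G_{t_j}$, so by Theorem \ref{thm1} their number is at most
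$$C\,t_j^2\,r_j^{-n}=C\,r_j^{-(n-2+2\alpha)} .$$
The concentric balls of radius $2r_j$ cover $N_j$. Hence the set $Z_\alpha$ of points that belong to infinitely many $N_j$ satisfies $\mathcal H^d(Z_\alpha)=0$ for all $d>n-2+2\alpha$. It follows that $Z:=\bigcap_{\alpha}Z_\alpha$ has dimension at most $n-2$.

If $x\in B_{1/2}\setminus Z$, then $x\notin Z_\alpha$ for some $\alpha$. So for all large $j$ there is a point $y\in B_{r_j}(x)\cap G_{t_j}$. Let $a$ and $\zeta_j$ be given by \eqref{eq-contact} at $y$, and set $\ell_j(w):=a+z_j\cdot(w-y)$. Every point of $B_{r_j}(x)$ has the form $y+h$ with $|h|<2r_j$, and then $|h|/t_j<2r_j^\alpha$. By the mean value theorem, both bounds in \eqref{eq-contact} differ from $z_j\cdot h$ by at most the right hand side of \eqref{eq-flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $|\nabla u|\le L$ in $B_4$. We first modify $F$ at large slopes. Choose $K$ so large that $Q(z):=K(|z|^2-(L+2)^2)$ satisfies $Q<F$ on $\ov B_{L+1}$ and $Q>F$ on $\partial B_{L+3}$. Define
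$$\tilde F:=\max(F,Q)\ \mbox{ in } B_{L+3},\qquad\tilde F:=Q\ \mbox{ outside } B_{L+3}.$$
Then $\tilde F$ is strictly convex, because it is so near each point, and $\tilde F=F$ on $B_{L+1}$. For $\varphi\in C_c^\infty(B_4)$, the function $s\mapsto\int_{B_4}\tilde F(\nabla u+s\nabla\varphi)$ is convex. For small $|s|$ it agrees with the energy for $F$, so it has a minimum at $s=0$. Since $\tilde F$ grows quadratically, competitors of finite energy belong to $W^{1,2}$ and the energy is continuous on $W^{1,2}$. By density, $u$ is a minimizer for $\tilde F$. From now on we write $F$ for $\tilde F$.

Theorem \ref{thm1} applies with $q=2$. The map $\nabla F^*$ is continuous, and it equals $\zeta/(2K)$ outside a compact set. Hence it is uniformly continuous on $\R^n$. By Lemma \ref{lem-Z} we have $\beta(x,r_j)\to0$ for every $x\in B_{1/2}\setminus Z$. Since $\beta(x,r)\le2\beta(x,r_j)$ for $r_{j+1}\le r\le r_j$, all these points are flat.

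It remains to estimate the mean oscillation. Suppose that $|u-\ell|\le\beta r$ in $B_r(x)$, where $\beta\le1$ and $\ell$ is affine with gradient $z$. Then $|z|\le L+1$. Take $\zeta\in\partial F(z)$ and set
$$\hat F(w):=F(w)-F(z)-\zeta\cdot(w-z)\ge0 .$$
The function $u$ is also a minimizer for $\hat F$. Let $0\le\eta\le1$ be supported in $B_r(x)$, with $\eta=1$ on $B_{r/2}(x)$ and $|\nabla\eta|\le4/r$. The gradient of the competitor $u+\eta(\ell-u)$ differs from $(1-\eta)\nabla u+\eta z$ by at most $4\beta$. Since $\hat F$ is convex and locally Lipschitz and $\hat F(z)=0$, the energy density of the competitor is at most $(1-\eta)\hat F(\nabla u)+C\beta$. Minimality gives
$$\int_{B_{r/2}(x)}\hat F(\nabla u)\,dy\le C\beta r^n ,$$
where $C$ depends only on $n$, $F$ and $L$. On the other hand,
$$\hat F(w)\ge F(w)+F(z)-2F\big(\tfrac{w+z}2\big).$$
By strict convexity and compactness, the right hand side is at least some $c(\eps)>0$ whenever $|w-z|\ge\eps$ and $|w|,|z|\le L+1$. We conclude that, for every $\eps>0$,
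$$r^{-n}\int_{B_{r/2}(x)}|\nabla u-z|\,dy\le C\eps+\frac{C\beta}{c(\eps)} .$$
At a flat point we can let $\beta\to0$ as $r\to0$, and then let $\eps\to0$.
\end{proof}

We turn to bounded minimizers. Condition \eqref{eq-M} clearly implies strict convexity. It also implies that $F$ is superlinear. Indeed, applied to $z=2se$ and $z'=se$, with $|e|=1$ and $s\ge1$, it shows that the slope of $F$ along any ray increases by at least $4^{1-m}\lambda$ each time $s$ is doubled. So Theorem \ref{thm1} and Lemma \ref{lem-Z} are available. The first task is to show that the slopes $z_j$ do not escape to infinity.

\begin{lem}[Convergence of the slopes]\label{lem-slopes}
Under the assumptions of Theorem \ref{thm3}, let $x\in B_{1/2}\setminus Z$. Then there exist an affine function $\ell$ and constants $C,\gamma>0$, depending on $x$, such that
$$\|u-\ell\|_{L^\infty(B_r(x))}\le C\,r^{1+\gamma},\qquad\mbox{for all small } r .$$
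\end{lem}

\begin{proof}
Let $z=\nabla F^*(\zeta)$, $z'=\nabla F^*(\zeta+e)$ and $\theta:=(|e|/\lambda)^{1/(m-1)}$. By \eqref{eq-M} and the Cauchy--Schwarz inequality,
$$|z-z'|\le\theta\,(1+|z|+|z'|)\le\theta\,(1+2|z|+|z-z'|).$$
Hence $|z-z'|\le4\theta(1+|z|)$ if $\theta\le1/2$. With $\gamma:=\alpha/(m-1)$, the estimate \eqref{eq-flat} becomes
\begin{equation}\label{eq-flat2}
\|u-\ell_j\|_{L^\infty(B_{r_j}(x))}\le C\,(1+|z_j|)\,r_j^{1+\gamma},\qquad\mbox{for all large } j .
\end{equation}
Comparing $\ell_j$ and $\ell_{j+1}$ on $B_{r_{j+1}}(x)$ we find
\begin{equation}\label{eq-incr}
r_j^{-1}|\ell_{j+1}(x)-\ell_j(x)|+|z_{j+1}-z_j|\le C\,(1+|z_j|+|z_{j+1}|)\,r_j^\gamma .
\end{equation}
For large $j$ this gives $1+|z_{j+1}|\le(1+Cr_j^\gamma)(1+|z_j|)$. As $\sum r_j^\gamma<\infty$, the sequence $z_j$ is bounded. Summing \eqref{eq-incr} shows that $\ell_j$ converges to an affine function $\ell$, with $|\ell-\ell_j|\le Cr_j^{1+\gamma}$ on $B_{r_j}(x)$. Together with \eqref{eq-flat2} this proves the lemma.
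\end{proof}

The second task is to pass from closeness of $u$ to closeness of $\nabla u$. Since $u$ is not known to be Lipschitz, we work with its Lipschitz envelopes. They only see the values of $F$ on a bounded set of slopes.

\begin{prop}[Flatness localizes the gradient]\label{prop-eps}
Let $F$ satisfy \eqref{eq-M}, and let $z_0\in\R^n$ and $0<\kappa\le1$. There exists $\eps>0$, depending only on $n$, $F$, $z_0$ and $\kappa$, with the following property. If $u$ is a minimizer and $|u-\ell|\le\eps$ in a neighborhood of $\ov B_3$, for an affine function $\ell$ with gradient $z_0$, then $|\nabla u-z_0|\le\kappa$ a.e. in $B_1$.
\end{prop}

\begin{proof}
The function $u-\ell$ is a minimizer for $F(z_0+\cdot)$. We apply Lemma \ref{lem-approx} to this pair, and we denote by $H$ and $v$ any one of the resulting integrands and the corresponding solution. Thus $|v|\le\eps$ on $\ov B_3$. By \eqref{eq-Fk} and \eqref{eq-M} there are $K,c>0$, depending only on $F$ and $z_0$, such that
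\begin{equation}\label{eq-Hloc}
|\nabla H(z)|\le K,\qquad\big(\nabla H(z)-\nabla H(z')\big)\cdot(z-z')\ge c\,|z-z'|^m,\qquad z,z'\in\ov B_1 .
\end{equation}
It is enough to show that $v$ is $\kappa$-Lipschitz in $B_1$, if $\eps$ is small in terms of $n,m,K,c,\kappa$. This property then passes to the a.e. limit $u-\ell$.

Assume that $\eps<\kappa/8$. For $\kappa/2\le\mu\le\kappa$ and $x\in B_2$ define
$$U_\mu(x):=\max_{|h|\le1/2}\big[v(x+h)-\mu|h|\big],\qquad V_\mu(x):=\min_{|h|\le1/2}\big[v(x+h)+\mu|h|\big].$$
Since $\mu/2>2\eps$, these values do not change if $x+h$ is allowed to range over all of $\ov B_3$. Hence $U_\mu$ and $V_\mu$ are $\mu$-Lipschitz, and $-\eps\le V_\mu\le v\le U_\mu\le\eps$. As $\mu$ increases, $U_\mu$ decreases and $V_\mu$ increases. At a point where $U_\mu>v$, the function $U_\mu$ is touched from below by a cone of slope $\mu$, away from its tip. The same holds for $V_\mu$ from above. Therefore
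\begin{equation}\label{eq-slope}
|\nabla U_\mu|=\mu\ \mbox{ a.e. on }\{U_\mu>v\},\qquad|\nabla V_\mu|=\mu\ \mbox{ a.e. on }\{V_\mu<v\}.
\end{equation}
We set
$$W_\mu:=U_\mu-V_\mu,\qquad D_\mu:=\{W_\mu>0\}=\{U_\mu>v\}\cup\{V_\mu<v\},$$
and we show in three steps that $D_\kappa\cap B_1$ is empty.

\smallskip
\noindent\textbf{Step 1.} \emph{For every Lipschitz $\varphi\ge0$ with compact support in $B_2$,}
\begin{equation}\label{eq-subsuper}
\int\nabla H(\nabla U_\mu)\cdot\nabla\varphi\,dx\le0\le\int\nabla H(\nabla V_\mu)\cdot\nabla\varphi\,dx .
\end{equation}
We prove the second inequality, which says that $V_\mu$ is a supersolution. The first one follows by applying it to $-v$ and $z\mapsto H(-z)$.

Let $f$ and $g$ be Lipschitz supersolutions, and let $\theta:=\min(1,(g-f)^+/\tau)$ with $\tau>0$. Test the inequality for $f$ with $\theta\varphi$ and the one for $g$ with $(1-\theta)\varphi$. Adding the two and using the monotonicity of $\nabla H$ we get
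$$\int\big[\theta\,\nabla H(\nabla f)+(1-\theta)\nabla H(\nabla g)\big]\cdot\nabla\varphi\ge\int\varphi\,\big[\nabla H(\nabla g)-\nabla H(\nabla f)\big]\cdot\nabla\theta\ge0 .$$
Letting $\tau\to0$ shows that $\min(f,g)$ is a supersolution.

Now take a dense sequence $h_i$ in $\ov B_{1/2}$. Each function $v(\cdot+h_i)+\mu|h_i|$ is a solution in $B_2$, so the minimum $V^N$ of the first $N$ of them is a supersolution. The functions $V^N$ converge uniformly to $V_\mu$. They are Lipschitz and semiconcave uniformly in $N$, because $v$ is smooth on $\ov B_{5/2}$. Hence $\nabla V^N\to\nabla V_\mu$ boundedly a.e., and the inequality passes to the limit.

\smallskip
\noindent\textbf{Step 2.} \emph{For $\kappa/2\le\mu<\mu'\le\kappa$ and every Lipschitz $\eta\ge0$ with compact support in $B_2$,}
\begin{equation}\label{eq-cacc}
c\,(\mu'-\mu)^m\int_{D_{\mu'}}\eta\,dx\le4K\int W_\mu\,|\nabla\eta|\,dx .
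\end{equation}
Let $w:=U_{\mu'}-V_\mu$, so that $0\le w\le W_\mu$. We use $\varphi=\eta w$ in \eqref{eq-subsuper}, for $U_{\mu'}$ and for $V_\mu$, and subtract. All gradients involved lie in $\ov B_1$, so \eqref{eq-Hloc} gives
$$c\int\eta\,|\nabla w|^m\le\int\eta\,\big[\nabla H(\nabla U_{\mu'})-\nabla H(\nabla V_\mu)\big]\cdot\nabla w\le2K\int W_\mu\,|\nabla\eta| .$$
By \eqref{eq-slope} and $|\nabla V_\mu|\le\mu$, we have $|\nabla w|\ge\mu'-\mu$ a.e. on $\{U_{\mu'}>v\}$. The same argument with $w=U_\mu-V_{\mu'}$ controls the set $\{V_{\mu'}<v\}$. Adding the two estimates yields \eqref{eq-cacc}.

\smallskip
\noindent\textbf{Step 3.} \emph{Iteration.} For $j\ge0$ let
$$\mu_j:=\kappa\,(1-2^{-j-1}),\qquad\rho_j:=1+2^{-j},\qquad d_j:=2^{-j-2},\qquad a_j:=|D_{\mu_j}\cap B_{\rho_j}| .$$
Choose $\eta_j$ with $\eta_j=1$ on $B_{\rho_{j+1}}$, $\eta_j=0$ outside $B_{\rho_j-d_j}$, and $|\nabla\eta_j|\le1/d_j$. Since $\mu_{j+1}-\mu_j=\kappa d_j$ and $W_{\mu_j}$ vanishes outside $D_{\mu_j}$, the estimate \eqref{eq-cacc} gives
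\begin{equation}\label{eq-rec}
a_{j+1}\le C\,\kappa^{-m}\,d_j^{-m-1}\,a_j\,\sup_{B_{\rho_j-d_j}}W_{\mu_j} .
\end{equation}
In particular $a_1\le C\kappa^{-m}\eps$. Now let $x\in B_{\rho_j-d_j}$. The function $W_{\mu_j}$ is $2$-Lipschitz and bounded by $1$. So the ball about $x$ of radius $d_jW_{\mu_j}(x)/2$ is contained in $D_{\mu_j}\cap B_{\rho_j}$, which means that $W_{\mu_j}(x)\le Ca_j^{1/n}/d_j$. Inserting this into \eqref{eq-rec} we obtain
$$a_{j+1}\le C\,\kappa^{-m}\,2^{(m+2)j}\,a_j^{1+1/n}.$$
If $\eps$, and hence $a_1$, is small enough, induction gives $a_j\le2^{-n(m+2)(j-1)}a_1$ for all $j\ge1$. Thus $a_j\to0$.

The open set $D_\kappa\cap B_1$ is contained in $D_{\mu_j}\cap B_{\rho_j}$ for every $j$, so it is empty. Therefore $v=U_\kappa$ in $B_1$, and $v$ is $\kappa$-Lipschitz there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $x\in B_{1/2}\setminus Z$, let $\ell$ be given by Lemma \ref{lem-slopes}, and let $z_0:=\nabla\ell$. For small $r$, the minimizer $u(x+r\,\cdot)/r$ differs in $B_4$ by at most $Cr^\gamma$ from an affine function with gradient $z_0$. Given $\kappa\in(0,1]$, Proposition \ref{prop-eps} shows that $|\nabla u-z_0|\le\kappa$ a.e. in $B_r(x)$, for all sufficiently small $r$. Hence $x$ is a continuity point of $\nabla u$, and the theorem follows from Lemma \ref{lem-Z}.
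\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Part (a) and the first assertion of part (b) follow from Theorems \ref{thm2} and \ref{thm3} by scaling and covering. In part (b), let $\Sigma$ be the set of points of $\Omega$ near which $\nabla u$ is not essentially bounded. It is relatively closed and contains no continuity point of $\nabla u$, so $\dim_{\mathcal H}\Sigma\le n-2$. In $\Omega\setminus\Sigma$ the function $u$ has a locally Lipschitz representative. If $F$ is smooth and $D^2F>0$, the Euler--Lagrange equation is uniformly elliptic on compact subsets of $\Omega\setminus\Sigma$. The De Giorgi--Nash theorem and Schauder estimates then give $u\in C^\infty(\Omega\setminus\Sigma)$.
\end{proof}

\end{document}
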